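\documentclass{amsproc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Exa}[Thm]{Example}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\PP{\mathbb P}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cV{\mathcal V}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\id{\mathrm{id}}

\begin{document}

\title[Convergence near a degenerate CR singularity]{Convergence of formal equivalences between real surfaces in $\C^2$ near a degenerate CR singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study real-analytic surfaces $w=P(z,\bar z)+O(k+1)$ in $\C^2$, where $P$ is homogeneous of degree $k\ge3$. If $P$ lies outside a nowhere dense set of measure zero, we prove that every formal equivalence between such surfaces converges, whatever the higher order terms are. This gives their complete holomorphic classification by a formal normal form. For real-valued $P$, where divergent automorphisms exist, we extend the Moser--Webster theorem on elliptic points to formally flat surfaces of any order.
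\end{abstract}

\maketitle

\section{Introduction and Main Results}

A CR singularity of a real submanifold $M$ of a complex space is a point near which the dimension of the complex tangent space is not constant. The first invariant of such a point was found by Bishop \cite{B}. A surface in $\C^2$ with a nondegenerate complex tangent can be written as
\begin{equation}\label{bishop}
w=z\bar z+\lambda(z^2+\bar z^2)+O(3),\qquad 0\le\lambda\le\infty,
\end{equation}
where $\lambda=\infty$ stands for $w=z^2+\bar z^2+O(3)$. A central question since then has been whether the formal invariants of a real-analytic $M$ determine it up to biholomorphism.

Moser--Webster \cite{MW} answered this positively for $0<\lambda<1/2$ and negatively for every non-exceptional $\lambda>1/2$; see also Gong \cite{G}. For $\lambda=0$, Moser \cite{Mo2} treated the surfaces formally equivalent to the quadric. Huang--Yin \cite{HY} constructed a formal normal form for all the others and proved that the formal equivalences between them converge. Burcea \cite{Bu1} used Fischer decompositions to carry the formal part of their theory over to codimension two in $\C^{N+1}$. A recent account of the subject is the survey of Gong--Stolovitch \cite{GS}.

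All these results concern contact of order two with the complex tangent. In general, a real-analytic surface in $\C^2$ with a complex tangent at $0$ is either a complex curve or can be written as
\begin{equation}\label{M}
w=\varphi(z,\bar z)=P(z,\bar z)+O(k+1),\qquad P(z,\bar z)=z^kp(\bar z/z),
\end{equation}
where $k\geq2$ and $p$ is a polynomial of degree $m$, with $1\le m\le k$ and $p(0)=0$. The singularity is called degenerate if $k\ge3$. Its lowest order invariants were studied by Harris \cite{Ha}, and its local hull in \cite{W,Bh,GKM}. Burcea \cite{Bu2} constructed a formal normal form for a class of real-valued $P$. We know of no earlier convergence theorem in this case. The Moser--Webster involutions are in general absent, and so is the flattening on which the convergence proof of \cite{HY} is based.

In this paper we solve the equivalence problem for generic degenerate CR singularities of every order. The hypotheses involve only the two rational maps of degree $m$
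\[
A(t)=p(t),\qquad B(t)=\bar p(1/t).
\]
Here and below, a bar over a power series means that its coefficients are conjugated.

\begin{Def}
The pull-back by $A$ of a finite measure $\mu_1$ on $\PP^1$ is the measure $A^*\mu_1:\psi\mapsto\int\sum_{A(t)=y}\psi(t)\,d\mu_1(y)$, where preimages are counted with multiplicity. A probability measure on $\PP^1$ is \emph{balanced} for $p$ if it is a pull-back by $A$ and also a pull-back by $B$.
\end{Def}

\begin{Def}
A \emph{cycle} is an ordered pair of distinct points $t_0,t_1\in\C^*$, critical neither for $A$ nor for $B$, with $A(t_0)=A(t_1)$ and $B(t_0)=B(t_1)$. Its \emph{multipliers} are
\begin{equation}\label{mult}
\nu=\frac{t_1}{t_0},\qquad \tau=\frac{A'(t_0)B'(t_1)}{A'(t_1)B'(t_0)}.
\end{equation}
The cycle is \emph{Diophantine} if there are $c,s>0$ such that $|\nu^i\tau^j-1|\ge c(|i|+|j|)^{-s}$ for all $(i,j)\in\mathbb Z^2\setminus\{0\}$.
\end{Def}

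The next two theorems are our main result.

\begin{Thm}\label{T1}
Let $M$ be a real-analytic surface \eqref{M}. Assume that
\begin{itemize}
\item[(a)] $p$ has no balanced measure, or
\item[(b)] $p$ has a Diophantine cycle.
\end{itemize}
Then every formal equivalence from $M$ to a real-analytic surface converges.
\end{Thm}

\begin{Thm}\label{T2}
Let $m\ge3$. Among the polynomials $p$ of degree $m$ with $p(0)=0$, condition {\rm(a)} holds on an open dense set and condition {\rm(b)} holds almost everywhere. In particular, for each $k\ge3$ the conclusion of Theorem \ref{T1} holds for all leading terms $P$ outside a nowhere dense set of measure zero.
\end{Thm}

So $k=2$ is the only order in which divergence occurs for a somewhere dense set of leading terms. No condition is placed on the terms of order higher than $k$. An explicit example satisfying (a) is
\[
w=z^{k-1}\bar z+\lambda\bar z^k+O(k+1),\qquad k\ge3,\quad 0<|\lambda|<1/k.
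\]

To state the classification, give $z$ weight $1$ and $w$ weight $k$. A formal map is \emph{normalized} if it equals $(z+f,w+g)$, where $f$ has only terms of weight $\ge2$ and $g$ only terms of weight $\geq k+1$. For $j\ge1$ and polynomials $f,g$ of weights $j+1$ and $j+k$, put
\begin{equation}\label{L}
L_j(f,g)=g(z,P)-P_z\,f(z,P)-P_{\bar z}\,\overline{f(z,P)}.
\end{equation}
Let $\mathcal N_j$ be the orthogonal complement of the image of $L_j$ in the space of homogeneous polynomials of degree $k+j$ in $(z,\bar z)$. Orthogonality refers to the real part of the Fischer product, in which the monomials $z^i\bar z^l$ are orthogonal with squared norms $i!\,l!$. Let $G_P$ be the group of maps $(az,cw)$ preserving the model $w=P(z,\bar z)$.

\begin{Thm}\label{T3}
Assume {\rm(a)} or {\rm(b)}. Each real-analytic surface $M$ of the form \eqref{M} is sent by exactly one normalized formal map to a formal surface
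\begin{equation}\label{NF}
w=P(z,\bar z)+\sum_{j\ge1}N_j(z,\bar z),\qquad N_j\in\mathcal N_j.
\end{equation}
Two such surfaces are biholomorphic if and only if their normal forms \eqref{NF} differ by an element of $G_P$. The automorphism group of $(M,0)$ is finite cyclic, unless $M$ is biholomorphic to the model.
\end{Thm}

Some condition on $P$ is necessary in Theorem \ref{T1}. If $m=k$ and a balanced measure has an atom, then the model has divergent automorphisms (Proposition \ref{sharp}). Real-valued leading terms are the basic example, and for them we have the following substitute. A surface is formally, or holomorphically, \emph{flat} if a transformation of that kind sends it into $\{\operatorname{Im}w=0\}$.

\begin{Thm}\label{T4}
Let $R(z,\bar z)$ be a real-valued homogeneous polynomial of degree $k\ge2$ such that $R(1,t)$ has a simple zero $t_0$ with $|t_0|\neq0,1$. Let $M:w=R(z,\bar z)+O(k+1)$ be real-analytic and formally flat. Then $M$ is holomorphically flat, and every real-analytic surface formally equivalent to $M$ is biholomorphic to $M$.
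\end{Thm}

For the surfaces \eqref{bishop} the condition on $R$ says that $0<\lambda<1/2$, and formal flatness is then automatic. Thus for $k=2$ we recover the result of \cite{MW}. We do not decide whether the series \eqref{NF} converges. The equivalence problem also remains open for the surfaces covered by neither Theorem \ref{T1} nor Theorem \ref{T4}, such as the non-flat perturbations of a real-valued leading term of degree $k\geq 3$.

The proofs start, as in \cite{MW}, from the two projections of the complexified surface onto $\C^2$. After blowing up the origin, the local exchanges of their sheets become holomorphic germs along the exceptional curve, and a formal equivalence conjugates each of them. Under (a), suitable compositions of these germs move a set with a large polynomial hull into the unit bidisc, and a majorant argument without small divisors applies. A cycle gives a germ with a fixed point and eigenvalues $\nu,\tau$. For $m=2$ these always satisfy the resonance $\nu^2\tau=1$, whereas for $m\ge3$ they vary independently.

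Condition (a) says that the correspondence $t\mapsto(A(t),B(t))$ is not weakly modular in the sense of Dinh--Kaufmann--Wu \cite{DKW}, who introduced that notion to study equidistribution. Contracting elements of a group were used to prove convergence of formal conjugacies by Cairns--Ghys \cite{CG}. Lemma \ref{moser} below adapts a majorant argument of Moser \cite{Mo1}.

Section 2 sets up the lifted equation. Sections 3 and 4 prove the two cases of Theorem \ref{T1}, and Section 5 proves Theorem \ref{T2}. The normal form is treated in Section 6 and flat surfaces in Section 7.

\section{Preliminaries, notations and the lifted equation}

We replace $\bar z$ by an independent variable $\zeta$ and write $\varphi^*(z,\zeta)=\bar\varphi(\zeta,z)$. Let $\wt M:w=\wt\varphi(z,\bar z)$ be a second surface of the form \eqref{M}. All objects attached to it carry a tilde. A formal equivalence from $M$ to $\wt M$ is an invertible formal map $F=(f,g)$ fixing $0$ such that
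\begin{equation}\label{basic}
g(z,\varphi)=\wt\varphi\circ\Phi,\qquad\text{where}\quad \Phi=\bigl(f(z,\varphi),\bar f(\zeta,\varphi^*)\bigr).
\end{equation}
By conjugation, also $\bar g(\zeta,\varphi^*)=\wt\varphi^{\,*}\circ\Phi$.

The linear terms of \eqref{basic} give $g_z(0)=0$, so $a=f_z(0)$ and $c=g_w(0)$ are nonzero. Comparing the terms of lowest order that involve $\zeta$, and then those that do not, we find
\[
\wt k=k,\qquad \wt P(az,\bar a\zeta)=cP(z,\zeta),\qquad g(z,0)=O(k+1).
\]
After composing with $(z/a,w/c)$ we may therefore assume that $\wt P=P$ and that $F$ is normalized. Then
\[
\Phi=\id+\sum_{d\ge1}\Phi_d,
\]
where $\Phi_d$ is a homogeneous polynomial map of degree $d+1$. In the rest of this section the condition $p(0)=0$ plays no role.

We blow up the origin by setting $\zeta=zt$. For $t\in\C^*$, both $(z,t)$ and $(\zeta,t)$ are coordinates near the exceptional curve $z=0$. We have
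\[
\varphi=z^k\cA(z,t),\qquad \varphi^*=\zeta^k\cB(\zeta,t),\qquad \cA(0,t)=A(t),\qquad\cB(0,t)=B(t),
\]
with $\cA,\cB$ holomorphic. The map $\Phi$ lifts to a formal map $(Z,T)=(z+O(z^2),\,t+O(z))$, again denoted by $\Phi$. Its components are power series in $z$ whose coefficients are polynomials in $t$.

An \emph{$A$-step} is a pair $(t_0,t_1)$ in $\C^*$ with $A(t_0)=A(t_1)$ and $A'(t_0)A'(t_1)\ne0$. Then $(z,\cA)$ is a local coordinate system both at $(0,t_0)$ and at $(0,t_1)$. We attach to the step the biholomorphic germ $\gamma$ from $(0,t_0)$ to $(0,t_1)$ that preserves $z$ and $\cA$. The \emph{$B$-steps} and their germs are defined in the same way from $B$ and $(\zeta,\cB)$.

A \emph{chain} is a finite, possibly empty, sequence of consecutive steps, and its germ is the composition of their germs. It has the form
\begin{equation}\label{germ}
\gamma(z,t)=\bigl(z\,n(t)+O(z^2),\ h(t)+O(z)\bigr).
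\end{equation}
The leading part $\gamma^0(z,t)=(z\,n(t),h(t))$ is the germ of the same chain for the model, so it depends only on $p$. In the coordinates $(z,\zeta)$ it is a map, homogeneous of degree one, defined on an open cone.

\begin{Lem}\label{conj}
For every chain, $\Phi\circ\gamma=\wt\gamma\circ\Phi$. The identity holds between power series in $z$ with coefficients holomorphic near the initial point of the chain.
\end{Lem}

\begin{proof}
By symmetry it suffices to consider one $A$-step $(t_0,t_1)$. By \eqref{basic},
\begin{equation}\label{lift}
Z=f(z,z^k\cA),\qquad Z^k\wt\cA(Z,T)=g(z,z^k\cA).
\end{equation}
Hence $(z,\wt\cA)\circ\Phi$ is invariant under $\gamma$. The maps $\Phi\circ\gamma$ and $\wt\gamma\circ\Phi$ therefore have the same composition with $(z,\wt\cA)$. They agree on $z=0$, and $(z,\wt\cA)$ is a coordinate system at $(0,t_1)$. So they are equal.
\end{proof}

The next lemma is an elementary case of the theorem of Eakin--Harris \cite{EH}.

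\begin{Lem}\label{descent}
Let $A'(t_0)\ne0$ and let $\psi(z,w)$ be a formal series. If $\psi(z,z^k\cA)$ converges near $(0,t_0)$, then $\psi$ converges. The same holds for $\psi(\zeta,\zeta^k\cB)$ when $B'(t_0)\ne0$. In particular, if the lifted map $\Phi$ converges near $(0,t_0)$ and $A'(t_0)\neq0$, then $F$ converges.
\end{Lem}

\begin{proof}
In the coordinates $(z,s)$ with $s=\cA$, the series is $\sum_d z^d\psi_d(s)$, where
\[
\psi_d(s)=\sum_{i+kl=d}\psi_{il}s^l .
\]
Convergence gives $|\psi_d|\le C^{d+1}$ on a disc centered at $A(t_0)$. The coefficients of a polynomial of degree at most $d$ are bounded by $C_1^{d+1}$ times its maximum on that disc. Thus $\psi$ converges. The last assertion follows from \eqref{lift}.
\end{proof}

Let $\mathcal L$ be the class of plurisubharmonic functions $U\not\equiv-\infty$ on $\C^2$ with $U(cx)=U(x)+\log|c|$. Each $U\in\mathcal L$ defines a probability measure $\mu_U$ on $\PP^1$. It equals $\frac1{2\pi}\Delta U(1,t)$ on $\C$ and $\frac1{2\pi}\Delta U(1/t,1)$ on $\PP^1\setminus\{0\}$. We call $U$ \emph{invariant} if $U(1,t)$ is a function of $A(t)$ and $U(1/t,1)$ is a function of $B(t)$. In that case $U\circ\gamma^0=U$ for every chain.

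\begin{Lem}\label{pot}
The balanced measures are exactly the measures $\mu_U$ with $U\in\mathcal L$ invariant.
\end{Lem}

\begin{proof}
If $U(1,t)=G(A(t))$, then $G(y)=\max_{A(t)=y}U(1,t)$ is subharmonic. So $\mu_U$ is a pull-back by $A$ on $\C$. A mass at $\infty$ is always a pull-back by $A$, because $A^{-1}(\infty)=\{\infty\}$. The same argument applies to $B$.

Conversely, let $\mu$ be balanced. Then $\mu=\mu_U$ for
\[
U(z,\zeta)=\int\log\frac{|\zeta-sz|}{\sqrt{1+|s|^2}}\,d\mu(s),
\]
where the integrand is $\log|z|$ at $s=\infty$. Since $\sum_{A(s)=y}\log|t-s|$ equals $\log|A(t)-y|$ up to a constant, $U(1,t)$ depends only on $A(t)$. Similarly $U(1/t,1)$ depends only on $B(t)$.
\end{proof}

\begin{Lem}\label{atom}
Suppose that a balanced measure has an atom. Then there are a homogeneous polynomial $H(z,\zeta)$ of degree $d\ge1$ and polynomials $\alpha,\beta$ with
\begin{equation}\label{H}
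H=z^d\alpha(A(t))=\zeta^d\beta(B(t)).
\end{equation}
Moreover, the multipliers of every cycle satisfy $\nu^d\tau^e=1$ for some integer $e\ge0$.
\end{Lem}

\begin{proof}
Along a fiber of $A$ or $B$, the mass of a point is proportional to the local degree of that map. Let $Y$ be the class of the atom under the equivalence relation generated by these fibers. Each point of $Y$ is joined to the atom by a sequence of distinct points in which any two neighbors lie in a common fiber. Along this sequence the mass changes only on entering or leaving one of the finitely many critical points. So the masses on $Y$ are rational multiples of each other and are bounded below.

Hence $Y$ is finite, and a multiple of the restriction of the measure to $Y$ is the pull-back of an effective divisor both by $A$ and by $B$. A homogeneous polynomial $H$ with this divisor satisfies \eqref{H}.

To a cycle $(t_0,t_1)$ we attach the chain formed by the $A$-step $(t_0,t_1)$ and the $B$-step $(t_1,t_0)$. Its germ \eqref{germ} satisfies
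\begin{equation}\label{cyc}
h(t_0)=t_0,\qquad n(t_0)=\nu,\qquad h'(t_0)=\tau.
\end{equation}
By \eqref{H} we have $n(t)^dH(1,h(t))=H(1,t)$. The lowest order terms at $t_0$ give $\nu^d\tau^e=1$.
\end{proof}

\section{Proof of Theorem \ref{T1} -- Case (a)}

Let $\D^2$ be the open unit bidisc, and let $\|\cdot\|_S$ denote the supremum of the modulus on a set $S$. Let $O$ be the set of points $x=(z,zt)$, with $z,t\ne0$, such that $\gamma^0(x)\in\D^2$ for some chain starting at $t$. This set is open and contains $\D^2$ minus the axes.

\begin{Lem}\label{expand}
If $p$ has no balanced measure, there is a compact set $S\subset O$ such that
\[
2^{\deg H}\,\|H\|_{\D^2}\le\|H\|_S
\]
for every homogeneous polynomial $H$ of positive degree.
\end{Lem}

\begin{proof}
Suppose not, and exhaust $O$ by compact sets $S_j$. We obtain homogeneous polynomials $H_j$ of degrees $d_j\geq1$ with $\|H_j\|_{\D^2}=1$ and $\|H_j\|_{S_j}<2^{d_j}$. The functions $d_j^{-1}\log|H_j|$ are locally uniformly bounded above and have maximum $0$ on the closed bidisc. By \cite[Theorem 4.1.9]{Ho}, a subsequence converges in $L^1_{\rm loc}$ to some $u\in\mathcal L$, and $u\le\log2$ on $O$. So the family
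\[
\mathcal F=\{v\in\mathcal L:\ v\le0\text{ on }O\}
\]
is not empty. Its members are $\le0$ on $\D^2$, hence bounded by $\log\max(|z|,|\zeta|)$. The upper semicontinuous regularization $U$ of $\sup\mathcal F$ is therefore the largest element of $\mathcal F$.

The function $G(y)=\max_{A(t)=y}U(1,t)$ is subharmonic on $\C$, and
\[
G(A(t))\le\log^+|t|+C.
\]
Thus $U_1(z,zt)=\log|z|+G(A(t))$ extends to an element of $\mathcal L$, and $U_1\ge U$.

Let $(z,zt)\in O$, and suppose that the $A$-fiber of $t$ contains neither $0$ nor a critical point. Each $t'$ in this fiber is joined to $t$ by an $A$-step, so $(z,zt')\in O$. Hence $U_1\le0$ on $O$ outside finitely many lines, and by the sub-mean value property on all of $O$. By maximality $U_1=U$, so $U(1,t)$ is a function of $A(t)$.

Exchanging the roles of $z$ and $\zeta$, we see that $U(1/t,1)$ is a function of $B(t)$. By Lemma \ref{pot}, $\mu_U$ is balanced. This is a contradiction.
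\end{proof}

\begin{proof}[Proof of Theorem \ref{T1} under {\rm(a)}]
We work in the coordinates $x=(z,\zeta)$ and rescale:
\[
\gamma_\eps(x)=\eps^{-1}\gamma(\eps x),\qquad \Phi_\eps(x)=\eps^{-1}\Phi(\eps x)=x+\sum_{d\ge1}\eps^d\Phi_d(x).
\]
By \eqref{germ}, $\gamma_\eps(x)$ is holomorphic in $(\eps,x)$ near $\eps=0$, where it equals $\gamma^0(x)$. Lemma \ref{conj} gives $\Phi_\eps\circ\gamma_\eps=\wt\gamma_\eps\circ\Phi_\eps$. For fixed $x$ this is the following identity of power series in $\eps$:
\begin{equation}\label{rec}
\sum_{d\ge1}\eps^d\Phi_d(x)=R_x\Bigl(\eps,\ \sum_{d\ge1}\eps^d\Phi_d\bigl(\gamma_\eps(x)\bigr)\Bigr),
\end{equation}
where $R_x(\eps,v)=\wt\gamma_\eps^{-1}(\gamma_\eps(x)+v)-x$. Since $\gamma$ and $\wt\gamma$ have the same leading part, $R_x(0,0)=0$.

Take $S$ from Lemma \ref{expand}. Every $x\in S$ has a chain with $\gamma^0(x)\in\D^2$, and the same germ serves all nearby points. By compactness there are $\rho,C>0$ such that, for each $x\in S$ and a suitable chain:
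\begin{itemize}
\item $\gamma_\eps(x)$ is holomorphic in $\eps$ and lies in $\D^2$ for $|\eps|\le\rho$;
\item $R_x$ is holomorphic, with components bounded by $C$, for $|\eps|,|v_1|,|v_2|\le\rho$.
\end{itemize}

Let $a_d$ be the larger of the norms on $\D^2$ of the two components of $\Phi_d$, and put $a(\eps)=\sum_{d\ge1}a_d\eps^d$. We write $\prec$ for coefficientwise majorization. By Cauchy's estimates, each component of $\Phi_d(\gamma_\eps(x))$ is $\prec a_d/(1-\eps/\rho)$. So each component of the right side of \eqref{rec} is $\prec\Theta(\eps,a(\eps))$, where
\[
\Theta(\eps,y)=\frac{C}{1-\eps/\rho}\Bigl(1-\frac{y}{\rho-\eps}\Bigr)^{-2}-C.
\]
This bound does not depend on $x\in S$. Taking suprema over $S$ and using Lemma \ref{expand}, we obtain
\[
\sum_{d\ge1}2^da_d\eps^d\prec\Theta(\eps,a(\eps)).
\]

Write $\Theta=cy+\Theta_1$ with $c=\partial_y\Theta(0,0)$. Then $\Theta_1$ has nonnegative coefficients, and the coefficient of $\eps^d$ in $\Theta_1(\eps,a(\eps))$ involves only $a_1,\dots,a_{d-1}$. It bounds $a_d$ as soon as $2^d\ge c+1$. Hence
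\[
a\prec q+\Theta_1(\eps,a),
\]
where the polynomial $q(\eps)$ collects the finitely many remaining terms of $a$. By the implicit function theorem, the equation $y=q+\Theta_1(\eps,y)$ has a convergent solution with $y(0)=0$. By induction on the degree, it majorizes $a$. Thus $\Phi$ converges, and so does $F$ by Lemma \ref{descent}.
\end{proof}

\begin{Exa}
Let $m\ge3$, and let $p$ be univalent near the closed unit disc. Then (a) holds. Indeed, each point of the closed disc shares its $A$-fiber with $m-1$ points outside it, counted with multiplicity. So a pull-back by $A$ of mass one gives mass at most $1/m$ to $\{|t|\le1\}$. Likewise a pull-back by $B$ gives mass at most $1/m$ to $\{|t|\ge1\}\cup\{\infty\}$. A balanced measure would force $2/m\geq1$.

This applies to $p=t+\lambda t^k$ with $k\ge 3$ and $0<|\lambda|<1/k$. For $p=t+\lambda t^2$, the same univalence condition is Bishop's ellipticity.
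\end{Exa}

\section{Proof of Theorem \ref{T1} -- Case (b)}

We use Siegel's theorem for maps \cite[\S28]{Ar}. It states that a holomorphic germ fixing a point of $\C^2$ is holomorphically linearizable if its linear part is diagonalizable and its eigenvalues satisfy
\[
|\lambda_1^i\lambda_2^j-\lambda_l|\ge c(i+j)^{-s}\qquad(i,j\geq0,\quad i+j\ge2,\quad l=1,2)
\]
for some $c,s>0$.

Let $(t_0,t_1)$ be a Diophantine cycle, and let $\gamma,\wt\gamma$ be its germs for $M$ and $\wt M$. Both fix $(0,t_0)$. By \eqref{germ} and \eqref{cyc}, both have triangular linear parts with eigenvalues $\nu$ and $\tau$, and these are distinct. So both are holomorphically conjugate to $\Lambda=\operatorname{diag}(\nu,\tau)$.

By Lemma \ref{conj}, in the linearizing coordinates $\Phi$ is a formal map commuting with $\Lambda$. Since $\nu$ and $\tau$ satisfy no multiplicative relation, this map is linear. Hence $\Phi$ converges near $(0,t_0)$, and $F$ converges by Lemma \ref{descent}. \qed

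\section{Proof of Theorem \ref{T2}}

We first find two obstructions to a balanced measure. Consider a cycle, with $n$ and $h$ as in \eqref{cyc}. Suppose that $\tau$ is a primitive root of unity of order $r\ge2$. Since the iterate $h^r$ commutes with $h$, we have
\begin{equation}\label{hr}
h^r(t)=t+O\bigl((t-t_0)^{r+1}\bigr).
\end{equation}
In this situation we put $N=\prod_{j=0}^{r-1}n\circ h^j$, and we denote by $\kappa$ the coefficient of $(t-t_0)^r$ in $\log N$.

\begin{Lem}\label{obstr}
If $p$ has a balanced measure without atoms, then every cycle has $|\nu|=1$. If in addition $\tau\neq1$ is a root of unity, then $\kappa=0$.
\end{Lem}

\begin{proof}
Let $\mu=\mu_U$ with $U$ invariant, and put $u(t)=U(1,t)$. Near $t_0$ we have
\begin{equation}\label{cob}
u\circ h+\log|n|=u.
\end{equation}
In particular $h$ preserves $\mu$.

Suppose that $|\nu|\ne1$. Inverting the germ if necessary, we may assume $|\nu|<1$. Then $u\circ h\ge u+\delta$ near $t_0$ for some $\delta>0$. Let $u^*(\rho)$ be the maximum of $u$ on $|t-t_0|\le\rho$. For some $C>1$ and all small $\rho$ we get $u^*(C\rho)\ge u^*(\rho)+\delta$. Therefore
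\[
u^*(\rho)\le\frac{\delta}{\log C}\log\rho+O(1).
\]
So $u$ has positive Lelong number at $t_0$, which is an atom of $\mu$. This proves the first claim.

For the second, \eqref{cob} gives $\log|N|=u-u\circ h^r$. If $h^r=\id$, then $N$ is constant and $\kappa=0$. Otherwise we use the Leau--Fatou flower theorem \cite[\S10]{Mi}. A punctured neighborhood of $t_0$ is covered by petals, and on each petal the iterates of $h^r$ or of $h^{-r}$ converge to $t_0$ locally uniformly. Since $\mu$ is invariant and has no atom at $t_0$, it vanishes on every petal. So $u=\operatorname{Re}G$ near $t_0$ with $G$ holomorphic. Then $\log N$ equals $G-G\circ h^r$ up to a constant, and \eqref{hr} gives $\kappa=0$.
\end{proof}

Next we complexify the parameters. Let $\mathcal P\cong\C^m$ be the space of polynomials of degree at most $m$ that vanish at $0$. Cycles, their multipliers and $\kappa$ make sense for any pair $A=p(t)$, $B=q(1/t)$ with $p,q\in\mathcal P$. Let $\cV$ be the set of $(p,q,t_0,t_1)$ such that $(t_0,t_1)$ is a cycle.

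Since $m\ge3$, Hermite interpolation shows that the linear forms $p(t_0)-p(t_1)$, $p'(t_0)$, $p'(t_1)$ are independent on $\mathcal P$. The same holds for the corresponding forms in $B$. Hence the map
\[
(p,q,t_0,t_1)\longmapsto\bigl(t_0,t_1,A'(t_0),A'(t_1),B'(t_0),B'(t_1)\bigr)
\]
makes $\cV$ a bundle over $\{(t_0,t_1)\in(\C^*)^2:t_0\ne t_1\}\times(\C^*)^4$ whose fibers are affine spaces of dimension $2m-6$. So $\cV$ is a complex manifold of dimension $2m$. By \eqref{mult}, the map $(\nu,\tau)$ is a submersion on $\cV$, and each hypersurface $\cV_\omega=\{\tau=\omega\}$ is connected.

\begin{Lem}\label{kappa}
For every root of unity $\omega\neq1$, the holomorphic function $\kappa$ is not identically zero on $\cV_\omega$.
\end{Lem}

\begin{proof}
Let $r$ be the order of $\omega$. Put $Q(t)=(t-1)(t-\nu)$ and take, up to additive constants,
\[
A=Q(t)(1+\eps t),\qquad B=t^{-2}Q(t).
\]
Then $(1,\nu)$ is a cycle with $\tau=\nu^{-2}(1+\eps)/(1+\eps\nu)$. Choose $\nu_0$ with $\nu_0^{-2}=\omega$. For small $\eps$ there is a holomorphic $\nu=\nu(\eps)$ with $\nu(0)=\nu_0$ and $\tau=\omega$.

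The $A$-step fixes $z$ and sends $t$ to $1+\nu-t-\eps Q(t)+O(\eps^2)$. The $B$-step fixes $\zeta$ and sends $z$ to $(1+1/\nu)\zeta-z$. So the composition of $\xi=\zeta-\nu z$ with the $B$-step is $\nu(z-\zeta)$, and
\[
\xi\circ\gamma^0=\nu\,\xi\,\bigl(1+\eps(t-1)+O(\eps^2)\bigr).
\]
Since $\xi=z(t-\nu)$, this says that
\[
n(t)\,\frac{h(t)-\nu}{t-\nu}=\nu\bigl(1+\eps(t-1)+O(\eps^2)\bigr).
\]
We multiply these identities over $t,h(t),\dots,h^{r-1}(t)$ and use \eqref{hr}. Up to a constant and to terms of order $r+1$ at $t=1$, we find
\[
\log N=\eps\sum_{j=0}^{r-1}\bigl(h_0^j(t)-1\bigr)+O(\eps^2),
\]
where $h_0$ is the map $h$ for $\eps=0$.

The map $h_0$ is the M\"obius transformation fixing $1$ and $\nu_0$ with multiplier $\omega$ at $1$. In the coordinate $y=(t-1)/(t-\nu_0)$ it is $y\mapsto\omega y$. As $t-1=(1-\nu_0)y/(1-y)$, the sum above equals $(1-\nu_0)\,r\,y^r/(1-y^r)$. Therefore
\[
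\kappa=r(1-\nu_0)^{1-r}\eps+O(\eps^2),
\]
which is nonzero for small $\eps\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\textbf{Step 1: local families of cycles.} The Jacobian of the two cycle equations with respect to $(t_0,t_1)$ vanishes only when $\tau=1$. So the projection $\cV\to\mathcal P^2$ is a local biholomorphism on $\{\tau\ne1\}$. It is algebraic, so the image of $\{\tau\ne1\}$ contains a nonempty Zariski open set.

Suppose that $(p,q)$ has two cycles $(t,\nu t)$ and $(t',\nu t')$, with $t\ne t'$ and the same $\nu\ne\pm1$. For fixed $(t,t',\nu)$ this imposes two linear conditions on $p$ and two on $q$. They are independent, as one sees by testing on the monomials of degrees $1$ and $2$. Such pairs $(p,q)$ thus lie in an algebraic set of dimension at most $3+(2m-4)<2m$.

The real subspace $q=\bar p$ of $\mathcal P^2$ is maximally totally real. Hence there is a proper real-algebraic set $\Sigma\subset\mathcal P$ with the following properties. If $p\notin\Sigma$, then $\deg p=m$, and $p$ has a cycle with $\tau\ne1$, and no two cycles of $p$ have the same multiplier $\nu\ne\pm1$.

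Each $p\notin\Sigma$ is the center of a small cube $W\subset\mathcal P\setminus\Sigma$ carrying a real-analytic family of cycles. This family embeds $W$ in $\cV$ as a maximally totally real submanifold. In particular, the differentials of $\log\nu$ and $\log\tau$ on $W$ are linearly independent over $\C$. Since $\Sigma$ is nowhere dense and of measure zero, it suffices to work in $W$.

\textbf{Step 2: (b) holds almost everywhere.} Put $\psi=i\log\nu+j\log\tau$ and $K=|i|+|j|\geq1$, where $i,j$ are integers. Shrink $W$, independently of $(i,j)$. Then all first partial derivatives of $\psi$ are $O(K)$, and one partial derivative of $\operatorname{Re}\psi$ or of $\operatorname{Im}\psi$ has modulus at least $cK$ throughout $W$.

On each line in the corresponding direction, the set where $|e^\psi-1|<\delta$ is covered by $O(K)$ intervals of length $O(\delta/K)$. So this set has measure $O(\delta)$ in $W$. In particular, $e^\psi\neq1$ almost everywhere. Now take $\delta=K^{-3}$. There are $4K$ pairs $(i,j)$ for each $K$, so the Borel--Cantelli lemma shows that the cycle is Diophantine for almost every $p\in W$.

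\textbf{Step 3: (a) is open.} A probability measure $\mu$ is a pull-back by $A$ exactly when
\[
\int\psi\,d\mu=\int\frac1m\sum_{A(t')=A(t)}\psi(t')\,d\mu(t)
\]
for all continuous $\psi$, and likewise for $B$. These identities are preserved when $\mu$ converges weakly and $p$ converges among polynomials of degree $m$. By weak compactness, the set of $p$ with a balanced measure is closed.

\textbf{Step 4: (a) is dense.} Suppose that every $p$ in such a cube $W$ has a balanced measure. By Step 2 and Lemma \ref{atom}, for almost every $p$ this measure has no atoms. By Lemma \ref{obstr} and continuity, $|\nu|=1$ on $W$.

Since $B(t)=\overline{A(1/\bar t)}$, the pair $(1/\bar t_0,1/\bar t_1)$ is also a cycle. Its first multiplier is $1/\bar\nu=\nu$. On a dense subset of $W$ we have $\nu\neq\pm1$, and there the two cycles coincide by Step 1. Hence $|t_0|=|t_1|=1$ on $W$. On the unit circle $|A'|=|B'|$, so $|\tau|=1$ as well. Thus $(\nu,\tau)$ is a submersion from $W$ to the real two-torus.

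Choose a root of unity $\omega\neq1$ in the range of $\tau$. The set $W_\omega=\{\tau=\omega\}\subset W$ has real dimension $2m-1$, so it is maximally totally real in $\cV_\omega$. On a dense subset of $W_\omega$ the multiplier $\nu$ is not a root of unity. There the balanced measure has no atoms by Lemma \ref{atom}, and so $\kappa=0$ by Lemma \ref{obstr}. It follows that $\kappa$ vanishes on $W_\omega$, and hence on the connected manifold $\cV_\omega$. This contradicts Lemma \ref{kappa}.

For the last assertion of the theorem, take $m=k$. The leading terms with $m<k$ form a hyperplane.
\end{proof}

\section{Proof of Theorem \ref{T3} -- The normal form and its uniqueness}

Under (a) or (b) no balanced measure has an atom; under (b) this follows from Lemma \ref{atom}.

\begin{Lem}\label{inj}
If no balanced measure has an atom, then $L_j$ is injective for every $j\ge1$.
\end{Lem}

\begin{proof}
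Suppose that $L_j(f,g)=0$ with $(f,g)\ne0$. The vector field
\[
X=f(z,P)\,\partial_z+\bar f(\zeta,P^*)\,\partial_\zeta
\]
satisfies $XP=g(z,P)$ and, by conjugation, $XP^*=\bar g(\zeta,P^*)$. It is nonzero because $z$ and $P$ are algebraically independent. In the coordinates $(z,t)$ we have
\[
X=z^j\bigl(a(t)\,z\partial_z+b(t)\,\partial_t\bigr),\qquad a=f(1,A),\qquad bA'=g(1,A)-kA\,f(1,A).
\]
Symmetric formulas hold in the coordinates $(\zeta,t)$, with $B$ in place of $A$.

Let $E=z\partial_z+\zeta\partial_\zeta$. If $b\not\equiv0$, let $\theta$ be the rational $1$-form defined by $\theta(E)=1$ and $\theta(X)=0$. Then $\theta=dz/z-(a/(bA'))\,dA$. If $b\equiv0$, then $X=HE$ with $H=z^jf(1,A)=\zeta^j\bar f(1,B)$, and we put $\theta=dH/(jH)$. In both cases there are rational $1$-forms $\eta_1,\eta_2$ on $\PP^1$ with
\[
\theta=\frac{dz}z+A^*\eta_1=\frac{d\zeta}\zeta+B^*\eta_2 .
\]
Hence $A^*\eta_1-B^*\eta_2=dt/t$.

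Let $\sigma_i$ be the finitely supported complex measure formed by the residues of $\eta_i$. It has total mass zero. Taking residues, we obtain
\[
\sigma:=A^*\sigma_1+\delta_\infty=B^*\sigma_2+\delta_0 .
\]
Here $\delta_\infty$ is a pull-back by $A$, and $\delta_0$ is a pull-back by $B$. So $\sigma$ is a pull-back by both maps, and it has total mass one. Its total variation, once normalized, is a balanced measure with finite support. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Consider a normalized map equal to $(z+f,w+g)$ plus terms of higher weight, where $f$ and $g$ have weights $j+1$ and $j+k$. By \eqref{basic}, it leaves the terms of $\varphi$ of degree less than $k+j$ unchanged, and it adds $L_j(f,g)$ to the terms of degree $k+j$. Applying such maps for $j=1,2,\dots$ we reach \eqref{NF}.

Suppose that a normalized map other than the identity sends one normal form to another, and take the least $j$ with $(f,g)\ne0$. Then $L_j(f,g)\in\mathcal N_j$, so $L_j(f,g)=0$. This contradicts Lemma \ref{inj} and proves uniqueness.

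An element of $G_P$ preserves the image of $L_j$. It acts on polynomials of degree $k+j$ as a scalar multiple of a unitary map, so it also preserves $\mathcal N_j$. By Section 2, a formal equivalence between two normal forms is a normalized map followed by an element of $G_P$. By uniqueness the normalized factor is the identity. Together with Theorem \ref{T1}, this gives the classification. It also identifies the automorphism group of $(M,0)$ with the stabilizer of its normal form in $G_P$.

Finally, $P$ is not a monomial, since otherwise $\delta_0$ would be balanced. So for $(az,cw)\in G_P$ the number $c$ is determined by $a$, we have $|c|=|a|^k$, and $a/|a|$ lies in a fixed finite group of roots of unity. If some $N_j$ is nonzero, an element fixing it has $|a|=1$, and the stabilizer is finite cyclic. If all $N_j$ vanish, $M$ is biholomorphic to the model by Theorem \ref{T1}.
\end{proof}

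\section{Proof of Theorem \ref{T4} -- Flat surfaces}

We first show that atoms are a true obstruction to Theorem \ref{T1}.

\begin{Pro}\label{sharp}
If $m=k$ and a balanced measure has an atom, then the model $w=P(z,\bar z)$ has divergent formal automorphisms.
\end{Pro}

\begin{proof}
Since $m=k$, in \eqref{H} the degrees of $\alpha$ and $\beta$ are at most $d/k$. So $H=Q_1(z,P)=Q_2(\zeta,P^*)$ for polynomials $Q_1,Q_2$ of weight $d$. The polynomials $Q_1+\bar Q_2$ and $i(Q_1-\bar Q_2)$ in $(z,w)$ are real-valued on the model, and at least one of them is nonzero. Call it $Q$. For any divergent series $a$ with real coefficients and $a(0)=1$, the map $(a(Q)z,\,a(Q)^kw)$ is a divergent automorphism of the model.
\end{proof}

We say that the monomial $x^iy^j$ has \emph{index} $i-kj$, and we put $u=x^ky$. The monomials of index $l$ are the products $\chi_lu^e$ with $e\ge0$, for a unique monomial $\chi_l(x,y)$. For $l\ge0$ we have $\chi_l=x^l$. We write $[\psi]_l$ for the part of a series $\psi$ of index $l$.

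\begin{Lem}\label{moser}
Let $\gamma$ be a holomorphic germ at $0\in\C^2$ with linear part $\Lambda=\operatorname{diag}(\nu,\nu^{-k})$, where $|\nu|\ne0,1$. Suppose that $\gamma$ leaves invariant a formal series $G=x^ky+O(k+2)$. Then, after a holomorphic change of coordinates tangent to the identity,
\begin{equation}\label{saddle}
\gamma(x,y)=\bigl(x\,n(u),\ y\,n(u)^{-k}\bigr),
\end{equation}
and $G$ is a series in $u$.
\end{Lem}

\begin{proof}
Write $\gamma=\Lambda+(S_1,S_2)$. By the Poincar\'e--Dulac theorem there is a formal map $\Psi=\id+(\psi_1,\psi_2)$, with $\psi_i=O(2)$ and $[\psi_1]_1=[\psi_2]_{-k}=0$, such that
\[
\gamma\circ\Psi=\Psi\circ\Gamma,\qquad \Gamma=\bigl(x\,n(u),\,y\,n_2(u)\bigr).
\]
Composition with $\Gamma$ preserves the index, so each $[G\circ\Psi]_l$ is invariant under $\Gamma$. If it is nonzero, its lowest term gives $\nu^l=1$, that is, $l=0$. Thus $G\circ\Psi=u+O(u^2)$ is a series in $u$. It follows that $u\circ\Gamma=u$, so $n_2=n^{-k}$.

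Put $\delta=n-\nu$. Separating indices in the conjugacy equation gives $x\delta=[S_1\circ\Psi]_1$ and
\begin{align*}
(n^l-\nu)[\psi_1]_l&=[S_1\circ\Psi]_l\qquad(l\ne1),\\
(n^l-\nu^{-k})[\psi_2]_l&=[S_2\circ\Psi]_l\qquad(l\ne-k).
\end{align*}
Since $|\nu|\ne1$, the reciprocals of the factors on the left are holomorphic functions of $\delta$ that are bounded on a fixed disc, uniformly in $l$.

For a series $\psi(x,y)$, let $\hat\psi(\rho)$ be obtained by taking the moduli of its coefficients and setting $x=y=\rho$. Put $V=\hat\delta+(\hat\psi_1+\hat\psi_2)/\rho$, so that $V(0)=0$. The equations above and Cauchy's estimates give
\[
V\prec\frac{C}{1-CV}\cdot\frac{\rho(1+V)^2}{1-C\rho(1+V)}
\]
for some $C$. The right side is divisible by $\rho$. So the corresponding equation has a convergent solution, which majorizes $V$. Hence $\Psi$ and $n$ converge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
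We use Section 2 with $P=R$. Since $R$ is real-valued, $A=R(1,t)$ and $B=t^{-k}A$. The point $t_1=1/\bar t_0$ is another simple zero of $A$. So $(t_0,t_1)$ is a cycle, with $\nu=|t_0|^{-2}\neq1$ and $\tau=\nu^{-k}$. Let $\gamma$ be its germ.

\textbf{Step 1: flattening.} By hypothesis some formal series $g(z,w)$ with nonzero linear part is real-valued on $M$. The polynomial $R$ contains a mixed monomial, since otherwise all zeros of $A$ would lie on the unit circle. Comparing the terms of order at most $k$, we see that after multiplication by a real constant $g$ equals $w$ plus terms of higher weight. The series
\[
G=g(z,\varphi)=\bar g(\zeta,\varphi^*)=z^k\bigl(A(t)+O(z)\bigr)
\]
is invariant under both steps, hence under $\gamma$. Its lowest term at $(0,t_0)$ is invariant under the linear part of $\gamma$. So this term is $x^ky$ in suitable linear coordinates that diagonalize the linear part.

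By Lemma \ref{moser} there is a holomorphic function $u$ near $(0,t_0)$ and a formal series $\sigma$, tangent to the identity, with $u=\sigma(G)$. By Lemma \ref{descent}, both $\sigma\circ g$ and $\sigma\circ\bar g$ converge. Hence so does $g_1=\frac12(\sigma+\bar\sigma)\circ g$. This function is real-valued on $M$, and the normalized map $(z,g_1)$ flattens $M$.

\textbf{Step 2: reduction to two unknown series.} Let $F=(f,g)$ be a formal equivalence from $M$ to a real-analytic surface $\wt M$. After composing with the inverse of a Taylor polynomial of $F$, we may assume that $F$ is normalized and that $\wt M$ has leading term $R$. By Step 1 we may also assume that $\varphi$ and $\wt\varphi$ are real-valued. Then $w=\varphi=\varphi^*$ is a holomorphic function near $(0,t_0)$, invariant under $\gamma$.

By Lemma \ref{moser}, after multiplying $y$ by a unit depending only on $u$, there are holomorphic coordinates in which $\gamma$ has the form \eqref{saddle} and $w=x^ky$. We choose such coordinates for $\wt M$ too. On every jet space, $\Lambda$ is the semisimple part of both $\gamma$ and $\wt\gamma$. So Lemma \ref{conj} implies that $\Phi$ commutes with $\Lambda$. Therefore
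\[
\Phi(x,y)=\bigl(x\,a(w),\ y\,b(w)\bigr),\qquad g=w\,a(w)^kb(w),
\]
for two formal series $a$ and $b$.

\textbf{Step 3: approximation.} Both $(z,\cA)$ and $(\zeta,\cB)$ are coordinate systems centered at $(0,t_0)$, and $w=z^k\cA=\zeta^k\cB$. For constants $(a,b)$ near $(a(0),b(0))$, put $\Phi_{a,b}(x,y)=(ax,by)$. Let $\wt z,\wt\zeta$ denote the functions $z,\zeta$ on the target. Expanding according to the index, we write
\[
\wt z\circ\Phi_{a,b}=\sum_{l\in\mathbb Z}\chi_l(z,\cA)\,f_l(w,a,b),\qquad
\wt\zeta\circ\Phi_{a,b}=\sum_{l\in\mathbb Z}\chi_l(\zeta,\cB)\,f^*_l(w,a,b),
\]
where all $f_l$ and $f_l^*$ are convergent. We know that $\wt z\circ\Phi=f(z,w)$, that $\wt\zeta\circ\Phi=\bar f(\zeta,w)$, and that $g$ is real-valued on $M$. So the series $a(w),b(w)$ solve the system
\begin{equation}\label{sys}
\begin{gathered}
f_l(w,a,b)=f_l^*(w,a,b)=0\quad(l<0),\\
f_l^*(w,a,b)=\bar f_l(w,\bar a,\bar b)\quad(l\ge0),\qquad a^kb=\bar a^k\bar b .
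\end{gathered}
\end{equation}

These are real-analytic equations in the real variable $w$ and the real and imaginary parts of $a$ and $b$. The ideal they generate is finitely generated. Artin's theorem \cite{A} states that a formal solution of a finite real-analytic system is approximated to any order by convergent solutions. So \eqref{sys} has a convergent solution $(a_1(w),b_1(w))$ that agrees with $(a(w),b(w))$ to any prescribed order. Put
\[
\check f(z,w)=\sum_{l\ge0}z^lf_l(w,a_1,b_1),\qquad \check g(w)=w\,a_1^kb_1,
\]
and let $\check\Phi=(x\,a_1(w),\,y\,b_1(w))$.

By \eqref{sys} we have $\wt z\circ\check\Phi=\check f(z,\varphi)$ and $\wt\zeta\circ\check\Phi=\bar{\check f}(\zeta,\varphi)$. In particular $\check f$ converges, by Lemma \ref{descent}. Since $\wt\varphi=x^ky$ on the target, we also have $\wt\varphi\circ\check\Phi=\check g(\varphi)$. So $(\check f,\check g)$ satisfies \eqref{basic} near $(0,t_0)$, and therefore identically. If the order of approximation is high enough, this map has the same linear part as $F$. It is then a biholomorphism from $M$ to $\wt M$.
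\end{proof}

\end{document}
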